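\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\p}{\mathbf p}

\title{Round-off periods and the correlation dimension of Anosov maps on the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the periods of the orbits obtained by iterating an Anosov diffeomorphism of the two-torus with rounding to a grid of mesh $1/N$. Grebogi, Ott and Yorke predicted in 1988 that round-off periods on a chaotic attractor are of order $N^{D/2}$, where $D$ is the correlation dimension. We prove this for almost every $\mathcal C^{1+\alpha}$ map near any dissipative Anosov diffeomorphism, when $\alpha>0$ is sufficiently small. We also prove that the orbits obey the limit law of random mappings: the rescaled length of an orbit is asymptotically Rayleigh, and its cycle occupies an independent, uniformly distributed fraction of it. The proof treats the rounded map as a convolution perturbation of the transfer operator and obtains $D$ from a twisted operator.
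\end{abstract}

\tableofcontents

\section{Introduction}

We consider an Anosov diffeomorphism $f$ of $\T^2$ that is iterated in fixed-point arithmetic, so that the result of each step is rounded to a grid of mesh $1/N$. Every computed orbit is eventually periodic. We are interested in its period $P_N$, and in the number $R_N$ of distinct points it contains, as $N\to\infty$.

Round-off periods have been measured many times \cite{Rannou,Levy,BJ,BR,Lanford}, and are usually compared with those of a uniformly random self-map of a finite set, which are of the order of the square root of its cardinality \cite{Harris}. Grebogi, Ott and Yorke \cite{GOY} pointed out that a chaotic attractor does not weight the grid points equally. They predicted that
\begin{equation}\label{goy}
P_N=N^{D/2+o(1)},
\end{equation}
where $D$ is the correlation dimension of the Sinai-Ruelle-Bowen (SRB) measure, and they used a random model to predict the distribution of periods. The birthday problem behind this model is well understood \cite{CP}. Whether a deterministic map follows the model has, as far as we know, remained open.

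Rigorous work on rounded maps mostly concerns a bounded number of iterations. For generic maps the rounding errors equidistribute over any fixed time \cite{Vladimirov}, and for generic expanding circle maps the fixed-time statistical error is known asymptotically \cite{GM}. The closest result on periods is due to Guih\'eneuf \cite{Guiheneuf}. He showed that the proportion of periodic grid points tends to zero for generic dissipative $\mathcal C^1$ and generic conservative $\mathcal C^r$ diffeomorphisms. On $\T^2$ this gives $P_N=o(N^2)$.

For orbits that are not rounded, the exponent in \eqref{goy} has a rigorous counterpart. Under mixing assumptions, the closest approach of typical orbit segments of length $n$ is $n^{-2/D+o(1)}$ \cite{BLR,GRS,Zhao}. This does not give \eqref{goy}. A rounded orbit is shadowed by a true orbit, but not necessarily by a typical one. Moreover, two rounded orbits may pass through neighbouring grid points without merging.

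In this paper we prove \eqref{goy} for almost every $\mathcal C^{1+\alpha}$ map near a dissipative Anosov diffeomorphism, for all small $\alpha>0$ (Theorem \ref{main}). The map is chosen once, independently of $N$, and no noise is added to the iteration. The law holds along a set of $N$ of density one that contains all large powers of two. We also obtain the limiting joint distribution of $R_N$ and $P_N$, which is that of a random mapping.

One ingredient of our proof follows an idea of Crimmins and Froyland \cite{CF}. They recognise a discretisation of an Anosov map, in their case a weighted Fourier truncation, as the convolution of the transfer operator with a stochastic kernel of full support. They then read statistical quantities off the leading eigenvalue of a twisted operator, which is stable under such perturbations. We use an analogue of the first step. The kernel is Gaussian and comes from one small-scale component of the map itself. A twisted eigenvalue also appears here, in the standard formula for $D$. The Banach spaces of \cite{GL} used in \cite{CF} require more than two derivatives, so we prove the stability we need with Gibbs measures. Perturbing a map at the points of a non-recurrent orbit is a familiar device in the theory of prevalence \cite{KH}. The new work lies in the stretches where two orbits are close, and therefore feel correlated perturbations. These stretches decide whether the orbits merge.

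The result has limits. The admissible $\alpha$ depends on the map, and we do not prove \eqref{goy} for $\mathcal C^2$ maps, for any explicit map, or for attractors other than the whole torus.

The paper is arranged in the following way. Section \ref{sec:review} collects estimates for SRB measures and relates $D$ to a twisted operator. Section \ref{sec:main} defines the random maps and states Theorem \ref{main}. In Section \ref{sec:conv} we compare rounded and exact orbits and show that the convolution perturbation mixes rapidly. Section \ref{sec:merge} determines the rate at which two orbits merge (Proposition \ref{rate}). Section \ref{sec:long} shows that the mergers of a long orbit with itself are asymptotically independent (Proposition \ref{poisson}) and deduces the theorem. Two appendices contain the longer proofs.

\section{A review of twisted transfer operators and the correlation dimension}\label{sec:review}

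In this section we fix notation and state the facts about unrounded orbits that we need. We use the standard theory of Anosov diffeomorphisms and Gibbs measures \cite{Bowen,BowenRuelle,KatokH}.

Let $T$ be an Anosov diffeomorphism of $\T^2$ with H\"older derivative. It is topologically mixing. We assume that $T$ is \emph{dissipative}, meaning that $|\det DT^k(p)|<1$ for some point $p$ of period $k$. This fails only if $T$ preserves an absolutely continuous probability measure.

Fix an adapted metric and small $\mathcal C^1$ balls $\U\subset\U'$ centred at $T$, the second having twice the radius of the first. Each $g\in\U'$ is conjugate to $T$. It expands $E^u$ and contracts $E^s$ by a factor of at least $\lambda>1$, and $g^{\pm1}$ are $\Lambda$-Lipschitz, where $\Lambda\ge e$. Given $\alpha\in(0,1)$ and $L>0$, let
\[
\G=\{g\in\U':\|g\|_{\mathcal C^{1+\alpha}}\le L\}.
\]
The letters $A$ (large), $c$ (small) and $\theta\in(0,1)$ denote constants that depend \emph{only on $T$}. The letter $C$, and the constants implied by $\asymp$ and $O(\cdot)$, may also depend on $\alpha$ and $L$. All of these may change from line to line. We shall impose finitely many conditions of the form $A\alpha<c$, and these define the number $\alpha_0$ in Theorem \ref{main}.

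Let $g\in\G$ have SRB measure $\mu$ and unstable and stable Jacobians $J^u,J^s$. Write $z_t=g^tz$, and let $\Delta(z,r)$ be the disc of radius $r$ about $z$. For a small fixed $\epsilon$ define
\[
B(z;s,t)=\{y:|y_i-z_i|\le\epsilon\text{ for }s\le i\le t\},\qquad U(z;s,t)=\prod_{s\le i<t}J^u(z_i).
\]
Replacing $\epsilon$ by a bounded multiple only changes $C$, and we do so without comment. Two points are \emph{$k$-close} if their orbits remain within $\epsilon$ for the next $k$ steps. The volume lemma and the Gibbs property give
\begin{equation}\label{gibbs}
\mu(B(z;s,t))\asymp U(z;s,t)^{-1},\qquad \mu(B_1\cap B_2)\le C\mu(B_1)\mu(B_2),
\end{equation}
where $B_1,B_2$ are Bowen balls over disjoint time intervals.

Code $g$ by a Markov partition, and let $\mathcal L$ be the transfer operator of the potential $\varphi_1=-\log J^u$. Twist it by
\[
\psi_\delta=-\log J^u-\delta\log J^s,\qquad \mathcal L(\delta)u=\mathcal L(e^{\psi_\delta}u),
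\]
after the usual passage to cohomologous one-sided potentials. The logarithm of the leading eigenvalue of $\mathcal L(\delta)$ is the pressure of $\varphi_1+\psi_\delta$. It increases with $\delta$ at rate at least $\log\lambda$, so it vanishes at a unique $\delta=\delta(g)$. We put $D=D(g)=1+\delta(g)$.

\begin{proposition}\label{dim}
Let $g,g'\in\G$ and let $r$ be small.
\begin{enumerate}
\item We have $\mu(\Delta(z,r))\le Cr^{1+c}$. If $r'\le r$ and $|z-z'|\le Ar$, then
\[
\mu(\Delta(z',r'))\ge C^{-1}(r'/r)^A\mu(\Delta(z,r)).
\]
\item We have $\int\mu(\Delta(z,r))\,d\mu(z)\asymp r^D$. If $\Lambda^{2k}r\le1$, then the integral over any $B(y;0,k)$ is at least $C^{-1}\Lambda^{-k}r^D$.
\item $|D(g)-D(g')|\le C\|g-g'\|_{\mathcal C^1}^\alpha$.
\end{enumerate}
\end{proposition}

By (2), $D$ is the correlation dimension of $\mu$, and in particular $D\le2$. This formula for $D$ belongs to the multifractal formalism of \cite{Simpelaere,PW}. We also need to know that a close approach of two orbits rarely comes together with another coincidence.

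\begin{lemma}\label{returns}
Let $z,z'$ be independent with law $\mu$, and let $r\le r'$ be small.
\begin{enumerate}
\item If $t\ne0$, then $\PP(|z_0-z_t|\le r)\le Cr^{1+c}$ and $\PP(z_0,z_t\text{ are $k$-close})\le C\theta^k$.
\item If $y,y'\in\{z,z'\}$ and $t\ne t'$, then
\[
\PP\bigl(|z_0-z'_0|\le r,\ \text{$y_t$ and $y'_{t'}$ are $k$-close}\bigr)\le C\log(1/r)\,r^D\theta^k.
\]
The bound also holds if $y'_{t'}$ is replaced by a non-random point, or if $y\neq y'$, $t=t'$ and $|t|\ge k+A\log(1/r)$.
\item $\PP(|z_0-z'_0|\le r,\ |z_t-z'_t|\le r')\le Cr^D(r'+\lambda^{-|t|}r'/r)^c$.
\end{enumerate}
\end{lemma}

The last result of this section carries these estimates over to perturbed orbits. From now on $N$ is large and $\ell=\log N$.

\begin{lemma}\label{shadow}
Let $g\in\G$ and $n\le e^{\ell^{1/4}}$. Let $x_{t+1}=g(x_t)+e_t(x_t)$, where the vector fields $e_t$ satisfy
\[
\|e_t\|_{\mathcal C^{1+\alpha}}\le1,\qquad\|De_t\|_\infty\le N^{-\alpha/2},\qquad\|e_t\|_\infty\le\zeta,\qquad N^{-1}\le\zeta\le N^{-1/2}.
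\]
If $x_0$ is uniform on $\T^2$, then there is a random point $z$, with law between $C^{-1}\mu$ and $C\mu$, such that $|x_t-z_t|\le\epsilon$ for $0\le t\le n$ and
\begin{equation}\label{track}
|x_t-z_t|\le C\zeta\qquad(A\ell\le t\le n).
\end{equation}
If $x_0$ is uniform on a disc of radius at least $1/N$, then \eqref{track} holds for some $z$ with law at least $C^{-1}\mu$.
\end{lemma}

These three statements are proved in Appendix \ref{app:review}.

\section{The round-off periods of almost every Anosov map}\label{sec:main}

In this section we state the main result. Let $[x]$ be the point of the grid $(N^{-1}\Z/\Z)^2$ nearest to $x$, with ties broken in a translation-invariant way. The \emph{rounded orbit} of $x$ under $f$ is given by $x_0=[x]$ and $x_{t+1}=[f(x_t)]$. Let $R_N$ be the least $t$ such that $x_t=x_s$ for some $s<t$, and let $P_N=t-s$.

To define ``almost every'' we use a Gaussian vector field. Fix a smooth function $\phi\ge0$ on $\R^2$, supported in $\Delta(0,1/2)$, with $\int\phi^2=1$. Let $K(x)=\int\phi(y)\phi(x+y)\,dy$. Then
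\[
K(0)=1,\qquad K\ge0,\qquad K(x)=0\ \text{ for }|x|\ge1,\qquad 1-K(x)\ge c\min\{1,|x|^2\}.
\]
For $j\ge2$ let $h_j$ be independent centred Gaussian vector fields on $\T^2$. The two components of $h_j$ are independent, and each has covariance
\[
a_j^2K(2^j(x-y)),\qquad a_j=j^{-3}2^{-(1+\alpha)j}.
\]
We call $h_j$ the \emph{level $j$} field. Its values on two sets at distance at least $2^{-j}$ are independent. We say that it is \emph{tame} if $\|D^kh_j\|_\infty\le ja_j2^{kj}$ for $k=0,1,2$. By the Gaussian tail bound for suprema, this fails with probability at most $Ce^{-cj^2}$. A tame field has $\mathcal C^{1+\alpha}$ norm $O(j^{-2})$, so $h=\sum_jh_j$ converges almost surely in $\mathcal C^{1+\alpha}$.

\begin{theorem}[Round-off periods]\label{main}
Let $T$ be a dissipative Anosov diffeomorphism of $\T^2$ with H\"older derivative. There are a $\mathcal C^1$ neighbourhood $\U$ of $T$ and a number $\alpha_0>0$ with the following property. Let $0<\alpha\le\alpha_0$, let $T_0:\T^2\to\T^2$ be any $\mathcal C^{1+\alpha}$ map, and let $f=T_0+h$. Let $x$ be uniform on $\T^2$ and independent of $h$. Then, on the event $f\in\U$:
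\begin{enumerate}
\item The period is governed by the correlation dimension: almost surely, both $\log P_N$ and $\log R_N$ are equal to
\[
\tfrac12D(f)\log N+O\bigl((\log N)^{3/4}\bigr)
\]
along a set of $N$ that has density one and contains all large powers of each integer $b\ge2$.
\item The orbit follows the random mapping law: there are a level $J=J(N)$ and a scale $b_N$, determined by $f-h_J$, such that $\log b_N/\log N\to D(f)/2$ in probability and
\[
\PP\bigl(R_N>\tau b_N,\ P_N\le uR_N\ \big|\ f-h_J\bigr)\longrightarrow u\,e^{-\tau^2/2}
\]
in probability, for all $\tau\ge0$ and $u\in[0,1]$.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $T_0$ is arbitrary, Fubini's theorem shows that (1) holds, for Lebesgue almost every $x$, for a set of maps that is prevalent \cite{HSY} in $\U\cap\mathcal C^{1+\alpha}$. One may of course take $T_0=T$.
\end{remark}

\section{Rounding as a convolution perturbation}\label{sec:conv}

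In this section we introduce the Markov chain that models a rounded orbit. Let $J$ be the largest integer with $a_J\ge e^{\sqrt\ell}/N$, and put
\[
\sigma=a_J,\qquad\rho=2^{-J},\qquad j_1=\lceil\ell^{3/4}\rceil,\qquad m=\lceil\ell^{\log\ell}\rceil,\qquad r_j=\frac{\sigma}{2^ja_j}.
\]
Thus level $J$ moves points by much more than the mesh, and its range of dependence $\rho$ satisfies $N^{\alpha/2}\le N\rho\le N^\alpha$. Two points at distance $r_j$ are moved apart by about $\sigma$ by level $j$. Note that $r_j$ increases with $j$ and that $r_J=\rho$.

We write $a\lesssim b$ if $a\le m^Cb$ for large $N$. An event is \emph{negligible} if it has probability $O(N^{-100})$. Define
\[
g=f-h_J,\qquad g_1=T_0+\sum_{j<j_1}h_j.
\]
Until the proof of Theorem \ref{main} we condition on $g_1$, and we assume that $g_1\in\U$ and $\|g_1\|_{\mathcal C^{1+\alpha}}\le L-1$. Outside a negligible event, the levels $j\ge j_1$ are all tame, as are the copies of them used below. Then $f,g\in\G$, and by Proposition \ref{dim}(3) the dimensions of $f$, $g$ and $g_1$ differ by $o(1/\ell)$. We may therefore write $D$ for any of them in powers such as $N^D$.

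Given $g$, the \emph{convolution chain} is
\[
X_{t+1}=[g(X_t)+\sigma\xi_t],
\]
where the $\xi_t$ are independent standard Gaussian vectors. Unless we say otherwise, $X_0$ is uniform on the grid. A measure evolves under this chain by the transfer operator of $g$, followed by convolution with a Gaussian kernel and by rounding. A rounded orbit of $f$ is a convolution chain for as long as each new point is at distance at least $\rho$ from its predecessors. The main result of this section is the following.

\begin{proposition}\label{mixing}
The convolution chain has a stationary law $\pi$. From any initial point, the law of $X_m$ is within $N^{-10}$ of $\pi$ in total variation. If $X'$ is an independent copy of $X$, if $y\in\T^2$, and if $A\ell\le t<t'\le t+50m$, then
\begin{equation}\label{free}
\PP(|X_t-y|<\rho)+\PP(|X_t-X_{t'}|<\rho)\lesssim\rho^{1+c},\qquad\PP(|X_t-X'_t|<\rho)\lesssim\rho^D.
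\end{equation}
For $t<A\ell$ these probabilities are $\lesssim\rho^c$.
\end{proposition}

In particular, a bounded number of pieces of the chain, separated by gaps of length $m$, are independent up to an error $O(N^{-10})$ in total variation. Those that begin after time $m$ are stationary up to the same error.

The proof rests on a comparison of rounded and exact orbits, which we state in the generality needed later. Consider one or two pairs of orbits, of prescribed lengths at most $m^2$, with independent uniform initial points. At time $t$ both points of the $i$th pair are moved by $F_{i,t}+H_{i,t}$, where the $F_{i,t}$ are given $\Lambda$-Lipschitz maps. We allow two choices of $H_{i,t}$:
\begin{itemize}
\item all of them are equal to $h_j$, for a single $j$ with $j_1\le j<J$; or
\item they are independent copies of $h_J$, in which case we put $j=J$.
\end{itemize}
The two points of pair $i$ at time $t$ carry the \emph{label} $(i,t)$. A configuration of grid points is \emph{$j$-regular} if the two points with each label are at distance at least $r_j$, except possibly at the final times. When $j<J$ we also require that points with different labels be more than $2^{1-j}$ apart.

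\begin{lemma}\label{transfer}
Let $\gamma$ be the configuration of the rounded orbits. Let $\hat\gamma$ be obtained by iterating without rounding and then rounding every point. For any set $\Gamma$ of $j$-regular configurations,
\[
\PP(\gamma\in\Gamma)=\bigl(1+O(e^{-\sqrt\ell/2})\bigr)\PP(\hat\gamma\in\Gamma)+O(N^{-100}).
\]
The same holds for any set of paths of length at most $m^2$ of one or two independent convolution chains. Here the initial point may be fixed, and prescribed translations by grid vectors may be inserted.
\end{lemma}

\begin{proof}
Along a regular configuration, or within $1/N$ of one, the values of $H_{i,t}$ at the points labelled $(i,t)$ are independent of all values used earlier. So one step from $(x,y)$ has a Gaussian density $p_{i,t}((x,y),\cdot)$, centred at $(F_{i,t}x,F_{i,t}y)$. In the coordinates $(x\pm y)/\sqrt2$ its components are independent, with standard deviations
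\[
s_\pm(x,y)=a_j\sqrt{1\pm K(2^j(x-y))}.
\]
Regularity gives $s_\pm\ge c\sigma$. The functions $s_\pm$ are Lipschitz with constant $O(a_j2^j)=O(1)$.

Fix a regular configuration $\gamma^0$, and let $w$ range over the product of the grid cells of its points. Then
\[
\PP(\gamma=\gamma^0)=\int\prod_{i,t}p_{i,t}(\gamma^0_{i,t},w_{i,t+1})\,dw,\qquad
\PP(\hat\gamma=\gamma^0)=\int\prod_{i,t}p_{i,t}(w_{i,t},w_{i,t+1})\,dw.
\]
In either model it is negligible that some increment exceeds $\ell$ standard deviations. Otherwise, replacing $\gamma^0_{i,t}$ by $w_{i,t}$ changes the mean and the standard deviations by $O(1/N)$. It therefore changes $\log p_{i,t}$ by $O(\ell^2/(N\sigma))$. There are $O(m^2)$ factors and $N\sigma\ge e^{\sqrt\ell}$, so summing over $\Gamma$ proves the claim. For convolution chains the argument is the same, with constant standard deviation $\sigma$.
\end{proof}

\begin{proof}[The proof of Proposition \ref{mixing}]
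Consider first the chain without rounding, started at a grid point. After one step its law dominates a constant multiple of the uniform law on a disc of radius $\sigma$. With probability at least $1/2$, the next $A\ell$ vectors $\xi_t$ have length at most $2\sqrt{\log\ell}$. Condition on them and apply Lemma \ref{shadow}. The chain ends within $C\sigma\sqrt{\log\ell}$ of a point whose law is at least $C^{-1}\mu$. After one more Gaussian step, its law is at least $\ell^{-C}$ times the convolution of $\mu$ with the uniform law on $\Delta(0,\sigma)$.

This lower bound does not depend on the initial point. By Lemma \ref{transfer}, rounding changes the law by $o(\ell^{-C})$ in total variation. Hence $O(\ell)$ steps of the convolution chain contract total variation by a factor $1-\ell^{-C}$, and the first assertion follows.

It now suffices to prove the remaining bounds for $t\le m$. Remove the rounding by Lemma \ref{transfer}, and apply Lemma \ref{shadow} with $\zeta=\sigma\ell=o(\rho)$. Then \eqref{free} follows from Proposition \ref{dim} and Lemma \ref{returns}(1). For $t<A\ell$, use instead that points within $\rho$ are $c\ell$-close, together with \eqref{gibbs} and Lemma \ref{returns}(1).
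\end{proof}

\section{The rate at which two orbits merge}\label{sec:merge}

In this section we describe what happens when two orbits come within $\rho$ of each other. Given $g$, the \emph{pair chain} moves $(X,Y)$ to
\[
\bigl([g(X)+H(X)],\,[g(Y)+H(Y)]\bigr),
\]
using a new copy $H$ of $h_J$ at each step. The two points move independently when $|X-Y|\ge\rho$. The pair \emph{merges} when $X=Y$.

Let $v=N(Y-X)$. Let $v^u,v^s$ be its components in the hyperbolic splitting of $g_1$ at $X$, and put $\|v\|=\max\{|v^u|,|v^s|\}$. Suppose that $|X-Y|\le N^{-1/10}$. A step of any map within $o(1)$ of $g_1$ in $\mathcal C^1$, rounded or not, sends $v$ to
\[
\tilde v=Dg_1(X)v+o(|v|)+O(1),
\]
where the last term is bounded in terms of $T$. So there are $M$ and $\lambda_1>1$, depending only on $T$, such that
\begin{equation}\label{cone}
|\tilde v^s|\le\lambda_1^{-1}\max\{\|v\|,M\},\qquad|\tilde v^u|\ge\lambda_1|v^u|\ \text{ if }|v^u|=\|v\|\ge M.
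\end{equation}
Call $v$ \emph{small} if $\|v\|<M$. Otherwise call it \emph{expanding} if $|v^u|\ge|v^s|$ and \emph{contracting} if not. By \eqref{cone}, an expanding vector remains expanding and grows geometrically. A contracting vector can only follow a contracting vector that is at least $\lambda_1$ times larger.

\begin{lemma}\label{resolve}
There is a constant $A_1$, depending only on $T$, for which $k_0=\lceil A_1\alpha\ell\rceil$ has the following property. Start the pair chain at distance less than $\rho$. With probability at least $1-N^{-5\alpha}$, at time $k_0$ either the pair has merged, or $v$ is expanding and $\|v\|\ge N^{2\alpha}$.
\end{lemma}

We enlarge $A_1$ so that $\lambda^{-k_0}\le N^{-3\alpha}$, and we put $\rho'=2\Lambda^{k_0}\rho\le N^{-1+A\alpha}$. For tame fields the pair stays within $\rho'$ during these $k_0$ steps.

Now take two independent stationary convolution chains $X,X'$, driven by $\xi,\xi'$. They make a \emph{contact} at time $0$ if $|X_0-X'_0|<\rho$ and $|X_{-k}-X'_{-k}|\ge\rho$ for $1\le k\le m$. In that case define $Y_0=X'_0$ and
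\begin{equation}\label{pair}
Y_{k+1}=\Bigl[g(Y_k)+\sigma\bigl(K_k\xi_k+\sqrt{1-K_k^2}\,\xi'_k\bigr)\Bigr],\qquad K_k=K\bigl((Y_k-X_k)/\rho\bigr).
\end{equation}
Then $(X_k,Y_k)$ is a pair chain. The contact is \emph{fatal} if this pair merges by time $k_0$. Let $\kappa=\kappa(g)$ be the probability of a fatal contact at time $0$. Our main technical result identifies this rate.

\begin{proposition}\label{rate}
With probability at least $1-e^{-\sqrt\ell}$ over the levels $j\ge j_1$, $j\ne J$, we have
\[
\log\kappa=-D\ell+O(\ell^{3/4}).
\]
\end{proposition}

The bound $\kappa\lesssim\rho^D$ from \eqref{free} is too weak by a power of $N$. Level $J$ cannot improve it, since it moves two points at distance much less than $\rho$ by almost the same vector. To recover the missing power we use the coarser levels, whose derivatives are random. This is done in Appendix \ref{app:rate}. We finish this section by proving the lemma.

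\begin{proof}[The proof of Lemma \ref{resolve}]
The vector $v$ is contracting for at most $A\alpha\ell$ steps. Once it is expanding, it reaches size $N^{2\alpha}$ within $A\alpha\ell$ further steps. It therefore suffices to show that a small non-zero vector becomes zero or expanding within $A$ steps with probability at least $c$.

Let $v$ be small. Since $N\sigma\to\infty$, the vector $N(g(X)+H(X))$ is uniform modulo $\Z^2$, up to $o(1)$ in total variation. Hence, up to the same error, $\tilde v$ is a random corner of a unit lattice square containing $Dg_1(X)v$, and its mean is $Dg_1(X)v$. Choose $\eta>0$ so small that non-zero lattice vectors have norm greater than $\eta$, and that any two lattice vectors with $|w^u|<\eta$ and $|w^s|\le M$ are collinear. The latter is possible because their determinant is an integer of modulus at most $AM\eta$.

Suppose that $|v^u|\ge\eta$. The mean of $\tilde v^u$ has modulus at least $\lambda|v^u|-o(1)$, and $\tilde v$ is bounded. So $|\tilde v^u|\ge(1+c)|v^u|$ with probability at least $c$. After $A$ such steps the vector is expanding.

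Suppose that $|v^u|<\eta$, so that $|v^s|>\eta$. Let $\eta_1>0$ be a small constant. If $\PP(|\tilde v^u|\ge\eta)\ge\eta_1$, then we reach the previous case with probability at least $\eta_1$. Otherwise, consider the corners with $|\tilde v^u|<\eta$. They lie on a line through the origin. They also lie in one closed quadrant, so $\tilde v^s$ does not change sign on them. Therefore
\[
\E|\tilde v^s|\le\lambda^{-1}|v^s|+2M\eta_1+o(1)\le(1-c)|v^s|,
\]
and $|v^s|$ decreases by a definite factor with probability at least $c$. After $A$ such steps, either $v=0$ or we have reached the previous case.
\end{proof}

\section{The first repetition of a long orbit}\label{sec:long}

In this section we return to the rounded orbit of $f$ and prove Theorem \ref{main}. Put
\[
\bar n=\lfloor N^{D/2+\alpha}\rfloor,\qquad\I=\{(s,t):50m\le s\le t-50m,\ t\le\bar n\}.
\]
Since $D\le2$ and $N\rho\le N^\alpha$, for small $\alpha$ we have
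\begin{equation}\label{counts}
\bar n^2\rho^D\le N^{4\alpha},\qquad\bar n\rho^{1+c}\le N^{-c/2}.
\end{equation}

\begin{proposition}\label{poisson}
Condition on $g$, with all its levels $j\ge j_1$ tame. The rounded orbit can be coupled with independent Bernoulli variables $(I_{s,t})_{(s,t)\in\I}$ of mean $\kappa$ so that the following holds with probability at least $1-N^{-\alpha/2}$. If some $I_{s,t}$ equals $1$, and $(s,t)$ is such a pair with least $t$, then
\[
P_N=t-s,\qquad t\le R_N\le t+k_0.
\]
\end{proposition}

\begin{proof}[The proof of Theorem \ref{main}]
Let $b_N=\kappa^{-1/2}$, and suppose that the conclusion of Proposition \ref{rate} holds. Then $m=o(b_N)$ and $\ell b_N\le\bar n$. The number of pairs in $\I$ with $t\le\tau b_N$ is $(\tau^2/2+o(1))\kappa^{-1}$. So the least $t$ with some $I_{s,t}=1$ exceeds $\tau b_N$ with probability $e^{-\tau^2/2}+o(1)$. Given this $t$, a corresponding $s$ chosen at random is uniform on $[50m,t-50m]$. Proposition \ref{poisson} now gives the limit in (2).

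The probability that $I_{s,t}=0$ for all $t\le\ell b_N$ is at most $e^{-\ell^2/3}$. The probability that $I_{s,t}=1$ for some pair with $t\le\ell b_N$ and $t-s\le e^{-\sqrt\ell}b_N$ is at most $\ell e^{-\sqrt\ell}$. Hence the estimate in (1) fails at a given $N$ with probability at most $e^{-\sqrt\ell/2}$. This bound is summable along the powers of any $b\ge2$. It is also summable over all $N$ with weight $1/N$, so the exceptional $N$ almost surely satisfy $\sum1/N<\infty$. They therefore have density zero.

So far we have assumed that $g_1\in\U$ and $\|g_1\|_{\mathcal C^{1+\alpha}}\le L-1$. Almost surely on the event $f\in\U$, there is an integer $L$ for which this holds for all large $N$. Since $\U$, $\alpha_0$ and $b_N$ do not depend on $L$, the theorem follows.
\end{proof}

\begin{proof}[The proof of Proposition \ref{poisson}]
We build the rounded orbit from one convolution chain by modifying the chain after each contact with its past.

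\paragraph{Step 1: Detours.}
Let $X$ be a convolution chain. Call $(s,t)\in\I$ a contact, or a fatal contact, if $(X_{s+k},X_{t+k})_k$ makes one at $k=0$. To each contact attach a \emph{detour} $(Y_k)$ as follows. For $k\le0$ let $Y_k=X_{t+k}$. For the next $k_0$ steps use \eqref{pair}, with $\xi_{s+k}$ and $\xi_{t+k}$ as the driving vectors. Then let $Y$ run as a convolution chain, coupled so that $Y_k=X_{t+k}$ for $k\ge2m$. By Proposition \ref{mixing}, this coupling succeeds with conditional probability $1-O(N^{-10})$. We ignore its failure.

\paragraph{Step 2: Excluding other close approaches.}
Say that two points are \emph{near} if their distance is less than $\rho$. Call $k$ the \emph{offset} of $X_{s+k}$, $X_{t+k}$ and $Y_k$. We exclude the following events, in which all times are at most $\bar n+50m$.
\begin{enumerate}
\item[(B1)] $X_s$ is near $X_t$ for some $s<t$ with $(s,t)\notin\I$.
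\item[(B2)] For some contact $(s,t)$, a point of offset $|k|\le10m$ is near a point $X_u$ with $u$ more than $20m$ from both $s$ and $t$.
\item[(B3)] For some contact, and for $Z_k=X_{t+k}$ or $Z_k=Y_k$, two of the points $X_{s+k},Z_k$ with different offsets in $[-20m,20m]$ are near.
\item[(B4)] For some contact, $X_{s+k}$ is near $X_{t+k}$ with $m<|k|\le20m$; or the contact is not fatal and $X_{s+k}$ is near $Y_k$ with $k_0\le k\le2m$.
\item[(B5)] Two contacts have all four of their times more than $10m$ apart, and their detours contain near points with offsets in $[0,2m]$.
\end{enumerate}
We bound each event by summing over all the times involved.

By Proposition \ref{mixing}, (B1) has probability $\lesssim\bar n\rho^{1+c}+\rho^c$. Similarly, (B2) has probability $\lesssim\bar n^2\rho^D(\bar n\rho^{1+c}+\rho^c)$. Both are at most $N^{-c}$ by \eqref{counts}.

For (B3) and (B4), fix $(s,t)$. By Proposition \ref{mixing}, the pieces of $X$ around $s$ and $t$ may be replaced by late pieces of two independent chains with uniform initial points. Consider first $Z_k=X_{t+k}$. Lemmas \ref{transfer} and \ref{shadow} replace the two pieces by independent true orbits, and near points become $c\ell$-close. By Lemma \ref{returns}(2), a contact together with the coincidence in (B3) has probability $\lesssim\rho^DN^{-c}$. The same bound holds for the first part of (B4).

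Now consider $Z_k=Y_k$. For $k\le k_0$ the point $Y_k$ is within $\rho'$ of $X_{t+k}$, so for these $k$ we may use $X_{t+k}$ instead, if we enlarge $\rho$ to $3\rho'$. There are $O((N\rho')^2)$ possible values of $Y_{k_0}-X_{t+k_0}$. At the cost of this factor we may replace the difference by an independent uniform choice among them. The resulting path is a convolution chain with one extra translation, independent of the piece around $s$. Lemma \ref{shadow} applies to it with $\zeta=2\rho'$. Lemma \ref{returns}(2) now bounds the probability of a contact together with (B3) by
\begin{equation}\label{detour}
m^C(N\rho')^2(\rho')^DN^{-c}\le\rho^DN^{-c/2},
\end{equation}
for small $\alpha$. The same bound holds for a contact whose detour passes near a prescribed point. By Lemma \ref{returns}(3), it also holds for a contact with $X_{s+k}$ near $Y_k$ and $k\ge c\ell$.

It remains to treat the second part of (B4) for $k_0\le k<c\ell$. By Lemma \ref{resolve}, outside an event of conditional probability $N^{-5\alpha}$, a non-fatal contact has an expanding difference of size at least $N^{2\alpha}$ at offset $k_0$. This is much larger than $N\rho$, and also than $N\sigma\ell$. The difference therefore keeps growing until offset $c\ell$, and the points are not near.

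Summing over $(s,t)$ with \eqref{counts}, we find that (B3) and (B4) have probability $\lesssim N^{-\alpha}$. Finally, the two contacts in (B5) are independent up to $O(N^{-10})$. By \eqref{counts} and \eqref{detour}, (B5) has probability $\lesssim N^{8\alpha-c}$.

\paragraph{Step 3: Recovering the rounded orbit.}
Suppose that none of (B1)--(B5) occurs. Then distinct contacts have all four times more than $10m$ apart. Indeed, if a time of one contact is within $10m$ of a time of another, then by (B2) both its times are within $20m$ of the times of the other. By (B3) the two contacts have the same lag $t-s$. By the definition of a contact their offset exceeds $m$, which contradicts (B4).

Let $\tilde X$ be $X$ with $X_{t+k}$ replaced by $Y_k$, for $0\le k\le2m$, at every contact. By (B1), every near pair of $X$ can be traced back along its lag, in steps of at most $m$, to a contact. By (B4) it has offset in $[0,m]$ from that contact, so its later point has been replaced. In view of (B2)--(B5), until the first merger the only near pairs of $\tilde X$ are of the form $(X_{s+k},Y_k)$ with $0\le k\le k_0$. No point belongs to two of them.

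Now reveal the values of $h_J$ one at a time along the rounded orbit of $f$. If the current point is near no earlier point, then the new value is a fresh Gaussian vector, as in the convolution chain. Suppose that it is near exactly one earlier point, which is itself near no other. Then the conditional law of the new value is its Gaussian regression on the value at that point, and this is \eqref{pair}.

The process $\tilde X$ can also be generated in time order. At a contact, generate the detour first, and then the replaced piece of $X$ from its conditional law. It then follows the two rules above until the pattern of near pairs just described first fails. At that moment, switch to the conditional law of $h_J$ given all the values so far. The result is a realisation of the rounded orbit. Outside (B1)--(B5) it agrees with $\tilde X$ up to its first repetition, which is the merger at the first fatal contact. If that contact is $(s,t)$, then $P_N=t-s$ and $t\le R_N\le t+k_0$.

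\paragraph{Step 4: Independence of the fatal contacts.}
We use the following result of Arratia, Goldstein and Gordon \cite[Theorems 2 and 3]{AGG}. Let $(I'_a)$ be a finite family of indicators with means $p_a$, and assign to each $a$ a set of neighbours containing $a$. The total variation distance between their joint law and the product of their marginals is $O(\beta_1+\beta_2+\beta_3)$. Here $\beta_1$ is the sum of $p_ap_{a'}$ over neighbours, $\beta_2$ is the sum of $\E I'_aI'_{a'}$ over distinct neighbours, and
\[
\beta_3=\sum_a\E\bigl|\E(I'_a-p_a\mid I'_{a'},\ a'\text{ not a neighbour of }a)\bigr|.
\]
Let $I'_{s,t}$ indicate a fatal contact. Call two pairs neighbours if a time of one is within $10m$ of a time of the other. Proposition \ref{mixing} gives
\[
p_a=\kappa+O(N^{-10}),\qquad\beta_3=O(\bar n^2N^{-10}),\qquad\beta_1\lesssim\bar n^3\rho^D\rho^{1+c}\le N^{-c}.
\]
Two distinct neighbouring contacts produce one of the coincidences in (B2), (B3) or the first part of (B4). The sums in Step 2 therefore give $\beta_2\le N^{-c}$. This completes the proof.
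\end{proof}

\appendix

\section{Proofs for Section \ref{sec:review}}\label{app:review}

In this appendix we prove Proposition \ref{dim} and Lemmas \ref{returns} and \ref{shadow}. Let $\varphi_2=\varphi_1+\psi_{\delta(g)}$, which has zero pressure, and let $\nu$ be its equilibrium state. We have
\begin{equation}\label{decay}
\sum_{0\le i<k}\varphi(z_i)\le A-ck\qquad(\varphi=\varphi_1,\varphi_2).
\end{equation}
For $g=T$ this holds because the Gibbs measures of cylinders decay exponentially. Pulled back by the conjugacy, the potentials depend continuously on $g\in\U'$ in the uniform norm. So \eqref{decay} persists when $\U'$ is small, with constants that do not depend on $\alpha$.

For $1\le k\le\infty$ we define a measure $\p_k$ on the subshift. Draw the symbols at times in $[-k,0)$ from $\nu$. Draw those before and those after this interval independently from $\mu$, and condition on admissibility. A Bowen ball contains a slightly longer cylinder, and is covered by boundedly many cylinders with comparable Birkhoff sums. Hence
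\begin{equation}\label{mixed}
\p_k(B(z;s,t))\asymp\exp\sum_{s\le i<t}\varphi^{(i)}(z_i),
\end{equation}
where $\varphi^{(i)}=\varphi_2$ for $-k\le i<0$ and $\varphi^{(i)}=\varphi_1$ otherwise. For finite $k$, comparison on long cylinders gives $d\p_k/d\mu\asymp\exp\sum_{-k\le i<0}\psi_{\delta(g)}(z_i)$.

\begin{proof}[The proof of Proposition \ref{dim}]
Let $n_-=n_-(z,r)$ be the least integer with $\prod_{-n_-\le i<0}J^s(z_i)\le r$. Let $n_+=n_+(z,r)$ be the least integer with $U(z;0,n_+)\ge1/r$. Both lie between $c\log(1/r)$ and $A\log(1/r)$. The stable and unstable leaves are one-dimensional, so bounded distortion and the local product structure give
\[
\Delta(z,r/C)\subseteq B(z;-n_-,n_+)\subseteq\Delta(z,Cr).
\]
By \eqref{gibbs}, $\mu(\Delta(z,r))\asymp r/U(z;-n_-,0)$. This proves (1), because $n_-(z,r')-n_-(z,r)\le1+A\log(r/r')$.

Comparing with \eqref{mixed}, we obtain
\begin{equation}\label{tilt}
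\mu(\Delta(z,r))^2\asymp r^D\p_\infty(\Delta(z,r)),\qquad
\mu(\Delta(z,r))\,d\mu(z)\le Cr^D\sum_{k\le A\log(1/r)}d\p_k(z).
\end{equation}
Summing the first relation over an $r$-net proves the first claim of (2). For the second claim, sum over the points of the net that lie in a slightly smaller Bowen ball. By \eqref{mixed}, that ball has $\p_\infty$-measure at least $C^{-1}\Lambda^{-k}$.

For (3), note that corresponding orbits of $g$ and $g'$ stay within $C\|g-g'\|_\infty$ of each other. The derivatives along them differ by $O(\|g-g'\|_{\mathcal C^1}^\alpha)$ and preserve common cones. Hence their Birkhoff sums of $\log J^u$ and $\log J^s$ over $k$ steps differ by $O(1+k\|g-g'\|_{\mathcal C^1}^\alpha)$. This bounds the difference of the pressures, and therefore of their zeros.
\end{proof}

\begin{proof}[The proof of Lemma \ref{returns}]
Suppose that $z_t$ and $z_{t'}$ are $k$-close, with $t<t'$. By the closing lemma, $z$ follows an orbit $y$ of period $t'-t$ during $[t,t'+k]$. By \eqref{decay} and \eqref{mixed},
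\[
\p_i(B(y;t,t'+k))\le C\theta^k\p_i(B(y;t,t')).
\]
For distinct periodic points $y$ the balls on the right are disjoint, by expansivity. So the event has probability at most $C\theta^k$ under each $\p_i$, and likewise under $\mu$.

If $|z_0-z_t|\le r$ with $t>0$, then $z$ follows $y$ during $[-c\log(1/r),\,t+n_+(y,r)-C]$. This Bowen ball has $\mu$-measure at most $Cr^{1+c}\mu(B(y;0,t))$. Summing over $y$ completes the proof of (1).

We turn to (2). Suppose first that the $k$-closeness involves only one of the two random orbits, say $z$. Integrate over $z'$ and use the second relation in \eqref{tilt}. The claim then follows from the bound just proved for $\p_i$, or, in the case of a non-random point, from \eqref{decay} and \eqref{mixed}.

Suppose next that $y=z$ and $y'=z'$. Given $z$, the condition $|z_0-z'_0|\le r$ makes $z'$ follow $z$ during $W=[-n_-+C,n_+-C]$. If $[t',t'+k]$ contains an interval of length $k/3$ inside $W$, then $z_{t+i}$ and $z_{t'+i}$ are $k/3$-close for some $i\le k$. This is the previous case. Otherwise $z'$ follows a prescribed orbit during an interval of length $k/3$ outside $W$. By \eqref{gibbs}, this has conditional probability at most $C\theta^{k}\mu(\Delta(z,r))$, and we integrate over $z$. When $t=t'$ and $|t|\ge k+A\log(1/r)$, only the second alternative occurs.

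For (3), suppose that $t>0$. The second condition makes $z'$ follow $z$ during $[t,t+n_+(z_t,r')-C]$. At the right end of this interval, the expansion since time $0$ is at least $\lambda^t/(Cr')$. At the right end of $W$ it is at most $C/r$. So the part of the interval outside $W$ has length at least
\[
c\min\{\log(1/r'),\ \log(\lambda^tr/r')\}-C,
\]
and we apply \eqref{gibbs} as before. The case $t<0$ is symmetric, with $n_-$ in place of $n_+$.
\end{proof}

\begin{proof}[The proof of Lemma \ref{shadow}]
Continue the orbit with $e_t=0$ up to time $n'=n+A\ell$. It is $C\zeta$-shadowed by the $g$-orbit of a point $w$. Choose a maximal $\epsilon/4$-separated set for the Bowen metric on $[0,n']$. It induces a partition whose atoms lie between Bowen balls of radii $\epsilon/8$ and $\epsilon/4$ about its points $y$.

The event that $w$ lies in the atom of $y$ is between two events of the form $\{|x_t-y_t|\le\epsilon'\text{ for }t\le n'\}$. Both have probability $\asymp U(y;0,n')^{-1}$. To see this, slice the torus into segments tangent to the unstable cone and use bounded distortion along their images, as in the usual volume lemma. The perturbations change the expansion by a factor of at most $\exp(Cn'(N^{-\alpha/2}+\zeta^\alpha))$, which is bounded.

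Now draw $z$ from $\mu$ conditioned on the atom of $w$. Its law is comparable to $\mu$ by \eqref{gibbs}. The orbits of $z$ and $w$ are within $\epsilon/2$ on $[0,n']$. By hyperbolicity they are within $1/N$ on $[A\ell,n]$.

For a disc, slice a fixed proportion of it into segments of length at least $c/N$ tangent to the unstable cone. After $A\ell/2$ steps each segment is a union of long unstable curves, on each of which the density has bounded distortion. By mixing, each such curve passes within $\epsilon/100$ of every point. The lower volume bound therefore holds on $[A\ell/2,n']$, and we repeat the construction on this interval.
\end{proof}

\section{The proof of Proposition \ref{rate}}\label{app:rate}

The proof has four steps. We express $\kappa$ through an experiment of bounded length, bound the mean of this experiment from above and from below, and show that it is concentrated. Throughout, $g_1$ is fixed and the finer levels are random. Put
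\[
r=r_{j_1},\qquad k_1=\lceil A_2\log(Nr)\rceil,\qquad n=4m,
\]
where $A_2$ is a constant depending only on $T$, chosen in Step 3. For large $N$ we have $\log(Nr)\le\alpha j_1$. In particular $k_1\le A\alpha j_1$ and $k_1=o(k_0)$.

\paragraph{Step 1: Reduction to uniform initial points.}
Run the pair chain from two independent uniform grid points. Let $E$ be the event that the distance first drops below $\rho$ during $[n-k_0,n]$, and that the pair has merged by time $n$. Let $E'\subseteq E$ be the event that, in addition, the distance is at least $r$ up to time $n-k_1$. We claim that
\begin{equation}\label{compare}
\kappa-N^{-D-c}\le\PP(E\mid g)\le m\kappa+N^{-D-c}.
\end{equation}
Until their distance drops below $\rho$, the two points are independent convolution chains. So $E$ produces a fatal contact at one of $k_0+1$ times, which gives the upper bound. Conversely, a fatal contact at time $n-k_0$ implies $E$, unless the points were also within $\rho$ before time $n-k_0-m$. By Proposition \ref{mixing} this exception has probability $\lesssim\rho^{D+c}$, which proves the lower bound.

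\paragraph{Step 2: The upper bound.}
Take $q\in\{1,2\}$ copies of the experiment that are independent given $g$, with events $E_i$. On $\bigcap_iE_i$, let $t_i(j)$ be the first time at which pair $i$ is at distance less than $r_j$, for $j_1\le j\le J$. Let $\eta$ be the least distance between points with different labels $(i,t)$, where $t\le t_i(j_1)+k_1$. We shall prove that
\begin{equation}\label{upper}
\PP(E)\lesssim r^D,\qquad\PP\bigl(E_1\cap E_2\cap\{\eta\le2^{1-j_1}\}\bigr)\lesssim r^{2D}2^{-cj_1}.
\end{equation}

Let $j$ be the least integer in $[j_1,J)$ with $2^{1-j}<\eta$, and let $j=J$ if there is none. The configuration stopped at the times $t_i(j)$ is $j$-regular. If $j>j_1$, then $\eta\le2^{2-j}$. The difference of a pair that merges is never expanding during $[t_i(J),n]$. So \eqref{cone} gives
\[
t_i(j_1)+k_1-t_i(j)\le A\log(r_j/r)+k_1+A\le A\alpha j.
\]

Fix $j$ and the times $t_i(j)$. Condition on every field except level $j$; when $j=J$, this means conditioning on $g$. Let $\Gamma$ be the set of stopped configurations that arise in this way for some tame value of the remaining fields. By Lemma \ref{transfer}, it suffices to bound the probability that the exact orbits round into $\Gamma$.

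If they do, then pair $i$ is within $2r_j$ at time $t_i(j)$. A change of the tame level $j$ field, together with rounding, alters each step by $O(2^{-j})$. Over $A\alpha j$ further steps this accumulates to $o(2^{-j/2})$, for small $\alpha$. Hence, if $j>j_1$, the continued exact orbits contain two points with different labels at distance at most $2^{-j/2}$.

Now condition on all the fields and apply Lemma \ref{shadow} to each exact orbit, with $\zeta=2\sigma\ell\le r_j$. We obtain $2q$ independent $g$-orbits with laws at most $C\mu$. Pair $i$ is within $Cr_j$ at time $t_i(j)$, and if $j>j_1$, then two points with different labels are $cj$-close. If these points belong to one pair, we apply Lemma \ref{returns}(2). If they belong to different pairs, we condition on one pair and apply the version of that lemma with a non-random point. With Proposition \ref{dim}(2), the probability is
\[
\lesssim r^{qD}\ \text{ if }j=j_1,\qquad\lesssim r_j^{qD}2^{-cj}\ \text{ if }j>j_1.
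\]
Since $r_j\lesssim r2^{\alpha(j-j_1)}$, summing over $j$ and over the times proves \eqref{upper} when $4\alpha<c$.

\paragraph{Step 3: The lower bound.}
We shall prove that
\begin{equation}\label{lower}
\PP(E')\gtrsim r^D(Nr)^{-A}.
\end{equation}
Here dissipation is used to force a merger. Put
\[
a=a_{j_1},\qquad\bar r=\Lambda^{3k_1}/N,\qquad n'=n-k_1-1.
\]
Then $N\bar r\le(Nr)^A$ and $\bar r=o(a)$. Let $p$ be the continuation to $g_1$ of the area-contracting periodic point of $T$. Let $V$ be the Bowen ball $B(p;0,k_1+1)$ for $g_1$. Since $\Lambda^{k_1}2^{-j_1}\to0$, it is comparable to the same ball for $g$.

We modify the experiment, replacing $h_{j_1}$ by an independent copy $h'$ in the step from time $n'$, and by another independent copy in the last $k_1$ steps. This does not change the probability of any configuration in which differently labelled points are more than $2^{-j_1}$ apart. Condition on all fields other than $h_{j_1}$ and $h'$, and assume that they are tame. Let $F$ be the map applied at time $n'$, without $h'$. Let $\Phi$ be the composition of the last $k_1$ rounded maps.

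Call a grid point $x$ \emph{good} if there is a grid vector $w(x)$ with
\[
\Phi(x+w(x))=\Phi(x),\qquad\ell^2r\le|w(x)|\le\bar r.
\]
Let $Q$ be a square of side $\bar r/2$ within distance $2a$ of $F(V)$. We claim that at least half of its grid points are good. The unrounded composition is $\Lambda^{k_1}$-Lipschitz, contracts area on $Q$ by a factor $O(e^{-ck_1})$, and is within $O(\Lambda^{k_1}/N)$ of $\Phi$. Hence the number of values of $\Phi$ on $Q$ is at most
\[
C\bigl(e^{-ck_1}(N\bar r)^2+\Lambda^{2k_1}N\bar r\bigr)\le Ce^{-ck_1}(N\bar r)^2.
\]
A fibre in $Q$ that contains a point that is not good has $O((\ell^2Nr)^2)$ elements. If $A_2$ is large, there are therefore only $o((N\bar r)^2)$ such points. This proves the claim.

For a pair $(x_-,y_-)$ at time $n'$, let $G(x_-,y_-)$ be the number of good points $x$ with
\[
|F(x_-)-x|\le a,\qquad|F(y_-)-F(x_-)-w(x)|\le\ell^2\sigma.
\]
For such an $x$ we have $|y_--x_-|\asymp|w(x)|$. So the standard deviation of $h'(y_-)-h'(x_-)$ lies between $\ell^2\sigma/C$ and $C\bar r$, while that of $h'(x_-)$ is $a$. The next rounded pair is therefore $(x,x+w(x))$ with probability at least $C^{-1}(Na)^{-2}(N\bar r)^{-2}$. Consequently the pair merges in this way with probability at least
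\[
\Psi(x_-,y_-)=C^{-1}(Na)^{-2}(N\bar r)^{-2}G(x_-,y_-).
\]

We estimate the mean of $\Psi$ for the exact orbits, rounded at time $n'$. By Lemma \ref{shadow}, the pair is within $C\sigma\ell$ of independent points $z,z'$ with laws at least $C^{-1}\mu$. If $z\in V$, then at least $c(Na)^2$ good points $x$ lie within $a/2$ of $F(z)$. Each of them is counted by $G$ whenever $z'$ lies in a certain disc of radius $\sigma$, at distance at most $A\bar r$ from $z$. By Proposition \ref{dim}(1) and (2),
\begin{equation}\label{psi}
\E\Psi\ge C^{-1}(N\bar r)^{-2}(\sigma/\bar r)^A\int_V\mu(\Delta(z,\bar r))\,d\mu(z)\ge C^{-1}r^D(Nr)^{-A}.
\end{equation}

Let $\Gamma$ be the set of configurations up to time $n'$ such that $\Psi>0$ and:
\begin{enumerate}
\item[(i)] the distance is at least $\rho$ before time $n-k_0$;
\item[(ii)] after $k_1+1$ further $g_1$-iterates are appended to each path, points with different labels are more than $2^{-j_1/2}$ apart;
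\item[(iii)] the distance is always at least $r$.
\end{enumerate}
If $\Psi>0$, then the final distance is $O(\bar r)$. By Lemmas \ref{shadow} and \ref{returns}(2), the exact orbits have $\Psi>0$ and violate (ii) with probability $\lesssim\bar r^D2^{-cj_1}$. They have $\Psi>0$ and violate (i) with probability $\lesssim\bar r^DN^{-c\alpha}$. Here we use Lemma \ref{returns}(3) and $\lambda^{-k_0}\le N^{-3\alpha}$, and for times less than $A\ell$ the last part of Lemma \ref{returns}(2). Both bounds are much smaller than \eqref{psi} when $\alpha$ is small.

Property (iii) follows from (i) and $\Psi>0$. Indeed, $Nw(x)$ is not expanding, because the pair $(x,x+w(x))$ merges, so it is contracting. The difference at time $n'$ has an image equal to $w(x)$ up to a relative error $o(1)$. By \eqref{cone} it is contracting too, and the difference grows as we go back to time $n-k_0$.

Thus \eqref{psi} remains true when restricted to $\Gamma$. The configurations in $\Gamma$ are $j_1$-regular, so Lemma \ref{transfer} gives the same lower bound for the rounded orbits. For tame fields, the last $k_1+1$ steps stay within $C\Lambda^{k_1}2^{-j_1}=o(2^{-j_1/2})$ of the appended iterates in (ii). So the resulting configurations have the same probability in the original experiment as in the modified one. They all belong to $E'$, and \eqref{lower} follows.

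\paragraph{Step 4: Concentration.}
Let $\kappa'=\PP(E'\mid g)$, so that $\E[(\kappa')^2]=\PP(E'_1\cap E'_2)$. On $E'_1\cap E'_2$, the definition of $\eta$ involves all points up to time $n$. The field $g-g_1$ has range of dependence $2^{-j_1}$. So if the configurations of the two pairs are further apart than this, their joint probability is the product of their probabilities. By \eqref{upper}, the remaining configurations contribute $\lesssim r^{2D}2^{-cj_1}$. Together with \eqref{lower}, this gives
\[
\frac{\operatorname{Var}\kappa'}{(\E\kappa')^2}\lesssim(Nr)^A2^{-cj_1}\le2^{-cj_1/2}
\]
for small $\alpha$. By Chebyshev's inequality, $\kappa'\gtrsim r^D(Nr)^{-A}$ outside an event of probability $\lesssim2^{-cj_1/2}$. By \eqref{upper} and Markov's inequality, $\PP(E\mid g)\le e^{j_1}r^D$ outside an event of probability $\lesssim e^{-j_1}$.

Finally, $r=N^{-1}e^{O(j_1)}$ and $\kappa'\le\PP(E\mid g)$. Inserting the two bounds in \eqref{compare} yields $\kappa=N^{-D}e^{O(j_1)}$. The exceptional probability is less than $e^{-\sqrt\ell}$ for large $N$, which proves Proposition \ref{rate}.\qed

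\end{document}
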